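\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}

\title{Rate of convergence to self-similarity for the Lifshitz--Slyozov
equation: the iterated logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the expansion in iterated logarithms that Lifshitz and Slyozov
predicted in 1961 for the supersaturation in Ostwald ripening. It holds
to every order, with universal coefficients, for initial data whose tail
is regular and decays like the exponential of a power. The data need not
be close to a self-similar solution. The size distribution converges to
the smooth self-similar profile at the exact rate $(\log t)^{-2}$. For
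oscillating tails and for a family of compactly supported data we compute
the first correction, and find that it is not universal. The proof joins
a gap estimate for the linearized equation to a global convergence result
without rate. The neutral modes of the linearization are removed by a
Schwarzian derivative.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Lifshitz--Slyozov equation}

In the late stage of a phase transition, large particles grow at the
expense of small ones. The mean-field theory of Lifshitz, Slyozov
\cite{LS} and Wagner \cite{W} describes the density $f(t,x)$ of particles
of size $x>0$ and the supersaturation $u(t)$ by
\begin{equation}\label{eq:LS}
 \partial_t f+\partial_x\big((u(t)-x^{-\nu})f\big)=0,
 \qquad
 \chi u(t)+\int_0^\infty x^n f(t,x)\,dx=\rho .
\end{equation}
We assume throughout that $\nu>0$, $n\ge1+\nu$, $\chi\ge0$ and $\rho>0$.
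For diffusion-limited growth, $x$ is the square of the radius and
$(\nu,n)=(1/2,3/2)$. For Wagner's reaction-limited growth, $x$ is the
radius and $(\nu,n)=(1,3)$. The original system of \cite{LS} has
$\chi>0$, and the case $\chi=0$ is called the LSW model.

Let
\[
 X(t):=\big(\nu(1+\nu)t\big)^{1/(1+\nu)},
\]
and let $\log_j$ be the $j$-th iterate of the logarithm. The following
statement is representative of our results.

\begin{thm}\label{thm:intro}
Suppose that $f_0(x)=c_0x^q e^{-c_1x^\alpha}$ for large $x$, with
$c_0,c_1,\alpha>0$ and $q\in\mathbb R$. Then every solution of
\eqref{eq:LS} with initial datum $f_0$ satisfies, for every $k\ge1$ and
as $t\to\infty$,
\[
 u(t)=\frac{1+\nu}{X(t)^\nu}\left(1-\frac\nu2\sum_{j=1}^k
 \frac1{(\log t\,\log_2t\cdots\log_jt)^2}
 +\frac{o(1)}{(\log t\cdots\log_kt)^2}\right).
\]
\end{thm}

This is a case of Theorem \ref{thm:main} below. For $\nu=1/2$ it says
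that the cube of the critical radius $1/u$ behaves like
\[
 \frac{2t}9\left(1+\frac3{4(\log t)^2}
 \Big(1+\frac1{(\log\log t)^2}\big(1+\cdots\big)\Big)\right).
\]
Lifshitz and Slyozov obtained this law by a formal argument.
Vel\'azquez \cite{V} studied the underlying hierarchy of time scales by
matched asymptotics, in connection with the Becker--D\"oring equations.

The rigorous results known to us concern the leading order. Niethammer
and Pego \cite{NP1} showed that for compactly supported data the long-time
behavior depends on the edge of the support, and need not be self-similar.
Niethammer and Vel\'azquez \cite{NV} proved convergence to the smooth
profile for suitable compactly supported data near it. Conlon \cite{C}
bounded the coarsening rate from both sides, and Conlon and Niethammer
\cite{CN} proved a weak form of global stability. Conlon and Dabkowski
obtained global stability for subcritical data \cite{CD1}, and selection
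of the critical profile in the diffusive Carr--Penrose model \cite{CD2}.
For $\chi>0$, see \cite{CGV}. To our knowledge, not even the first
logarithmic correction had been proved.

\subsection{The equation in self-similar variables}

A \emph{characteristic} is a solution of $\dot x=u(t)-x^{-\nu}$. We say
that it \emph{dies} when it reaches $0$.

\begin{dfn}
Let $f_0\ge0$, with $0<\int(1+x^n)f_0<\infty$. A \emph{solution} of
\eqref{eq:LS} consists of a continuous function $u\ge0$ on $[0,\infty)$
and of the images $f(t)$ of $f_0$ under the flow of the living
characteristics, subject to the second equation in \eqref{eq:LS}.
\end{dfn}

For existence theory we refer to \cite{CG,NP2}. We do not use uniqueness.

Let $\psi_t(x)$ be the initial point of the characteristic that is at
$x\ge0$ at time $t$. The primitive $F(t,x):=\int_x^\infty f$ satisfies
$F(t,x)=F_0(\psi_t(x))$. Put
\[
 b:=\frac n{1+\nu},\qquad S:=-\frac1b\log F,\qquad
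 B(t):=S(t,0),\qquad a:=S-B(t).
\]
We call $S$ the \emph{label} of a characteristic, since it is constant
along it, and we call $a$ its \emph{height}. The function $B$ is
continuous and nondecreasing. The position of the label $S$ is denoted by
$x(t,S)$, and $x_0(S):=x(0,S)$.

Now set $\tau:=\log t$ and $r:=x/X(t)$, and define $\eps$ and $g$ by
\[
 u(t)=\frac{1+\nu}{X(t)^\nu}\big(1-\nu\eps(\tau)\big),
 \qquad g(\tau,r)=X(t)^{n+1}f(t,X(t)r).
\]
The characteristics become
\begin{equation}\label{eq:r}
 \frac{dr}{d\tau}=-W(r)-\eps(\tau),\qquad
 W(r):=\frac{r^{-\nu}+\nu r-1-\nu}{\nu(1+\nu)} .
\end{equation}
Here $W(1)=W'(1)=0$ and $W''(r)=r^{-\nu-2}$. The smooth self-similar
profile, which corresponds to $\eps=0$, is
\[
 g_\rho(r):=c_\rho\frac{e^{-bT(r)}}{W(r)}\mathbf 1_{\{r<1\}},
 \qquad T(r):=\int_0^r\frac{dr'}{W(r')},
\]
with $c_\rho$ chosen so that $\int r^ng_\rho=\rho$.

\subsection{Main results}

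We describe an unbounded tail by the function $\Phi(y):=\log x_0(e^y)$,
which is affine when $F_0(x)=e^{-x^\alpha}$. Our two hypotheses involve
only large $y$.
\begin{itemize}
\item[(H0)] $\Phi$ is $C^3$, $\Phi'$ lies between two positive constants,
and $\Phi''$ and $\Phi'''$ are bounded and uniformly continuous.
\item[(H1)] $\Phi$ is $C^3$, $\Phi'$ has a finite positive limit, and
$\Phi'''(y)=O(y^{-2-\theta})$ for some $\theta\in(0,1)$.
\end{itemize}
Under (H1) we have $\Phi''=O(y^{-1-\theta})$ and
$\Phi'=\Phi'(\infty)+O(y^{-\theta})$, so (H0) holds too. The data of
Theorem \ref{thm:intro} satisfy (H1): for them $\Phi$ is affine up to a
term that is $O(ye^{-y})$ together with its derivatives.

Write
\[
 \pi_j(\tau):=(\tau\log\tau\cdots\log_j\tau)^{-2},\qquad
 \EE_k:=\frac12\sum_{j=0}^k\pi_j ,
\]
where $\pi_0(\tau)=\tau^{-2}$.

\begin{thm}\label{thm:main}
Assume {\rm(H1)}. Then, for every $k\ge0$,
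\begin{equation}\label{eq:main}
 \eps(\tau)=\EE_k(\tau)+o(\pi_k(\tau))\qquad(\tau\to\infty).
\end{equation}
Moreover, there are $c,C>0$ such that for large $\tau$
\begin{equation}\label{eq:rate}
 \frac c{\tau^2}\le\int_0^\infty(1+r^n)\,|g(\tau,r)-g_\rho(r)|\,dr
 \le\frac C{\tau^2}.
\end{equation}
\end{thm}

Some hypothesis on the tail is necessary. Let
$\{\Phi,y\}:=\Phi'''/\Phi'-\frac32(\Phi''/\Phi')^2$ denote the Schwarzian
derivative.

\begin{thm}\label{thm:first}
\begin{enumerate}
\item Under {\rm(H0)},
\[
 \tau^2\eps(\tau)=\tfrac12+\{\Phi,y\}\big|_{y=\log\tau}+o(1).
\]
\item Let $\chi=0$. Suppose that the support of $f_0$ ends at
$x_*<\infty$, and that $F_0(x)=\exp(-c_1(x_*-x)^{-\alpha})$ just below
$x_*$, with $c_1,\alpha>0$. Then
\[
 \tau^2\eps(\tau)\to\tfrac12(1-\alpha^{-2}).
\]
\end{enumerate}
\end{thm}

Thus, within the class (H0), the first Lifshitz--Slyozov correction is
valid if and only if $\{\Phi,y\}\to0$. It fails for
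$\Phi(y)=y+\frac12\sin y$, although this tail lies between two
exponentials. With no regularity at all, a one-sided statement remains.

\begin{prp}\label{prp:any}
If the support of $f_0$ is unbounded, then for every $k$ there are
arbitrarily large $\tau$ with $\eps(\tau)>\EE_k(\tau)$.
\end{prp}

This elementary fact is a version of the classical nonoscillation
criteria \cite{H}, and it is essentially the reasoning of \cite{LS}. It
gives no upper bound on $\eps$ and does not exclude oscillations.

We take the plan of the proof from the work of Ca\~nizo, Mischler and
Mouhot \cite{CMM} on Smoluchowski's equation. They linearize in
self-similar variables, find a gap by working with the primitive of the
solution, and use it to sharpen a cruder global convergence result.

Here the double zero of $W$ creates an obstacle. Near $r=1$, equation
\eqref{eq:r} is almost a Riccati equation, and its M\"obius symmetries
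give three neutral modes. We therefore prove a gap estimate modulo
quadratic polynomials. Its nonlinear form says that $\eps(\tau)$ is close
to the Schwarzian derivative of the position with respect to the label,
taken among the particles that are about to die. Those particles reached
the neighborhood of $r=1$ at a time $\sigma\approx\beta\log\tau$, for a
constant $\beta$. Following the Schwarzian derivative back to that time
gives
\[
 \eps(\tau)\approx\frac1{2\tau^2}
 +\frac{\beta^2}{\tau^2}\,\eps(\beta\log\tau),
\]
and iteration of this relation produces \eqref{eq:main}.

Other ingredients also have precedents. Lemma \ref{lem:flow} is a form
of the Koebe principle \cite{MS}, and comparison with a quadratic vector
field is central in \cite{CN}. In Section \ref{sec:global} we normalize
by the largest particle, as in \cite{NP1}, and compare with constant
histories, in the spirit of \cite{CD1}. That step uses compactness, so
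our error terms are not effective.

Section \ref{sec:dist} contains distortion inequalities for the flow.
Section \ref{sec:gap}, which needs only the notation, proves the linear
estimate. Section \ref{sec:mom} gives bounds on the moments. In Section
\ref{sec:local} we prove the theorems for solutions that converge to
$g_\rho$, and in Section \ref{sec:global} we show that all the solutions
in question do converge.

\section{Distortion inequalities}\label{sec:dist}

\subsection{Notation}

The letters $c,C$ stand for positive constants that may depend on the
solution. We write $A\asymp A'$ when $cA\le A'\le CA$. Subscripts $S$,
$T$, $x$, $Y$, $w$ denote derivatives at fixed time. We use the identities
\begin{equation}\label{eq:schw}
\begin{gathered}
 \{r,S\}=\{T,S\}+\{r,T\}T_S^2,\qquad \{S,T\}=-S_T^2\{T,S\},\\
 (S_T^{-1/2})_{TT}=-\tfrac12\{S,T\}S_T^{-1/2},
\end{gathered}
\end{equation}
which hold for any increasing $C^3$ changes of variable. If a family
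$y(t,S)$ solves $\dot y=V(t,y)$, then
\begin{equation}\label{eq:evol}
 \frac d{dt}\log y_S=V',\qquad
 \frac d{dt}\partial_S\log y_S=V''y_S,\qquad
 \frac d{dt}\{y,S\}=V'''y_S^2 ,
\end{equation}
where primes are derivatives in $y$.

For $r<1$ we use the coordinate $T\in[0,\infty)$, and for $r>1$ the
coordinate $T_+:=\int_2^r dr'/W\in\mathbb R$. Let $\omega(T)$ and
$\omega_+(T_+)$ be the function $1/W$ in these coordinates. Then
\eqref{eq:r} reads
\begin{equation}\label{eq:T}
 \frac{dT}{d\tau}=-1-\eps\,\omega(T),\qquad
 \frac{dT_+}{d\tau}=-1-\eps\,\omega_+(T_+).
\end{equation}
Since $\partial_T=W\partial_r$, we have $\omega'=-W'/W$,
$\omega''=W'^2/W-W''$ and $\{r,T\}=WW''-W'^2/2$. Hence, as $r\to1$ and in
either coordinate,
\begin{equation}\label{eq:omega}
\begin{gathered}
 |r-1|\asymp|T|^{-1},\qquad \omega\asymp T^2,\qquad
 \omega''=1+O(|T|^{-1}),\\
 \omega'''=O(T^{-2}),\qquad \{r,T\}=O(|T|^{-3}).
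\end{gathered}
\end{equation}
The function $\omega$ increases from $\omega(0)=0$, and
$|\omega''|\le C\omega'/T$ for all $T>0$. The function $\omega_+$
decreases, and it decays exponentially at $+\infty$ together with its
first three derivatives.

Finally, let $M_j(t):=\int x^jf$, $N:=M_0=e^{-bB}$ and
$\bar u:=M_{n-1-\nu}/M_{n-1}$.

\subsection{Distortion of the flow}

\begin{lem}\label{lem:flow}
The map $\psi_t$ is increasing and convex, $(\psi_t')^{-1/2}$ is convex,
and
\[
 0\le\frac{\psi_t''(x)}{\psi_t'(x)^2}\le\frac2{\psi_t(x)-\psi_t(0)} .
\]
\end{lem}

\begin{proof}
The field $V=u-x^{-\nu}$ has $V''<0<V'''$. By \eqref{eq:evol}, the
forward flow is concave and has nonnegative Schwarzian derivative. By
\eqref{eq:schw}, the function $\Lambda:=(\psi_t')^{-1/2}$ is then convex
and nonincreasing. Therefore
\[
 \psi_t(x)-\psi_t(0)=\int_0^x\Lambda^{-2}
 \le\int_0^\infty\frac{dy}{(\Lambda(x)+|\Lambda'(x)|y)^2}
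 =\frac1{\Lambda(x)|\Lambda'(x)|}.
\]
It remains to note that $\psi_t''/\psi_t'^2=2\Lambda|\Lambda'|$.
\end{proof}

For all the data in Theorems \ref{thm:main} and \ref{thm:first}, there is
$S_0\ge1$ such that
\begin{equation}\label{eq:x0}
 x_0\in C^3,\qquad x_0'>0,\qquad |x_0''|\le Cx_0'/S
 \qquad\text{on }[S_0,\infty).
\end{equation}
Define the length scale $L(t):=x(t,B(t)+1)$.

\begin{lem}\label{lem:dist}
Assume \eqref{eq:x0} and $B(t)\ge S_0$. At every height $a>0$,
\begin{gather}
 -\frac Ca\le\partial_S\log x_S\le\frac CS,\label{eq:K}\\
 x_S(t,S)\le\frac Ca\big(x(t,S)-x(t,S-a/2)\big),\label{eq:K2}\\
 c\min(a,1)\,L\le x(t,S)\le C(1+a)^CL.\label{eq:K3}
\end{gather}
Consequently $M_j\asymp NL^j$ for $0\le j\le n$, and the heights above
$A$ contribute at most $Ce^{-cA}M_j$ to $M_j$.
\end{lem}

\begin{proof}
From $x_S=x_0'/\psi_t'$ we get
\[
 \partial_S\log x_S=\frac{x_0''}{x_0'}-\frac{\psi_t''}{\psi_t'^2}\,x_0'.
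\]
By \eqref{eq:x0} and $a\le S$, we have
$x_0(S)-x_0(B)\ge x_0(S)-x_0(S-a/2)\ge ca\,x_0'(S)$. So Lemma
\ref{lem:flow} gives \eqref{eq:K}.

The upper bound in \eqref{eq:K} shows that
$x_S(t,S)\le(S/S')^Cx_S(t,S')$ for $B<S'<S$. Integrating this gives
\eqref{eq:K2} and \eqref{eq:K3}. The last claims follow from
$M_j=bN\int_0^\infty x(t,B+a)^je^{-ba}\,da$.
\end{proof}

\section{A gap for the linearized equation}\label{sec:gap}

Regard $z:=r^n$ as a function of $T$. Its derivative $z'=nr^{n-1}W$ is
bounded, because $n\ge1+\nu$. Set
\[
 m(T):=z'(T)e^{-bT},\qquad m_0:=\int_0^\infty m,\qquad
 K(s):=\int_0^\infty m(T)\,\omega(T+s)\,dT .
\]
We will see in Section \ref{sec:local} that the linearization of
\eqref{eq:LS} at $g_\rho$ is the Volterra equation
\begin{equation}\label{eq:volt}
 K(0)\eps+K'*\eps=P,
\end{equation}
where $*$ is convolution on $[0,\tau]$ and $P$ is determined by the
initial perturbation. The kernel $K'$ grows linearly. The following
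factorization reveals the stable part of the equation.

\begin{lem}\label{lem:Q}
Let $\varpi:=(1-r)/W$, as a function of $T$, and let
\[
 Q(s):=\int_0^\infty m(T)\big(\varpi(T+s)+1+\nu\big)\,dT.
\]
Then $K(0)=Q(0)$ and $K'=Q'+Q$. The function $Q'$ decreases from a finite
value $Q'(0)$ to the limit $m_0>0$, and $Q'(s)-m_0\le C/s$.
\end{lem}

\begin{proof}
We have $\varpi'=-1-(1-r)W'/W$. The identity $\nu W+1-r=-rW'$ then gives
$\omega'=\varpi'+\varpi+1+\nu$, and so $K'=Q'+Q$. Also
\[
 \int m(\omega-\varpi)=\int nze^{-bT}\,dT=\frac nb\,m_0=(1+\nu)m_0,
\]
which is the equality $K(0)=Q(0)$.

Expand $W=\sum_{j\ge2}w_j(1-r)^j$, where all $w_j>0$. Then $1+\varpi'$ is
the mean of $j$ for the weights $w_j(1-r)^j$. Hence $\varpi'$ decreases
in $T$, and $\varpi'=1+O(1/T)$ at infinity. Finally, $Q'(0)$ is finite
because $\varpi'$ is integrable at $0$ and $m$ is bounded.
\end{proof}

\begin{prp}[Gap estimate]\label{prp:gap}
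Let $R$ be large, let $\eps$ be continuous on $[0,R]$, and let
$\lambda\in\mathbb R$, with $|\eps|,|\lambda|\le\delta$. Suppose that
some $P\in C^2[R/2,R]$ satisfies
\[
 |K(0)\eps+K'*\eps-P|\le\eta,\qquad |P''-m_0\lambda|\le\eta
 \qquad\text{on }[R/2,R].
\]
Then $|\eps(R)-\lambda|\le C(\eta+\delta R^{-1/2})$, with $C$ depending
only on $\nu$ and $n$.
\end{prp}

\begin{proof}
Write $\eta':=\eta+\delta R^{-1/2}$ and $y:=Q*\eps$. By Lemma
\ref{lem:Q}, $y'+y=P+O(\eta)$ on $[R/2,R]$. Both $y$ and $P$ are
$O(\delta R^2+\eta)$. On $[3R/4,R]$, the function
$\tilde P(\tau):=\int_0^{R/4}e^{-s}P(\tau-s)\,ds$ therefore satisfies
\[
 \tilde P=y+O(\eta'),\qquad \tilde P'+\tilde P=P+O(\eta'),\qquad
 \tilde P''=m_0\lambda+O(\eta').
\]
In particular $\tilde P'=y'+O(\eta')=Q(0)\eps+Q'*\eps+O(\eta')$.

Define a $C^1$ function $v$ by $Q(0)(v+\lambda)=\tilde P'-Q'*\eps$. Then
$v=\eps-\lambda+O(\eta')$. Differentiating, and using
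$Q'(\tau)=m_0+O(1/R)$, we obtain
\begin{equation}\label{eq:delay}
 Q(0)v'+Q'(0)v=|Q''|*(\eps-\lambda)+O(\eta').
\end{equation}
The kernel $|Q''|$ has total mass $Q'(0)-m_0$, and mass at most
$CR^{-1/2}$ beyond $\sqrt R$.

Let $\mu(s):=\sup_{[s,R]}|\eps-\lambda|$ for $s\ge3R/4$. On
$[s+\sqrt R,R]$, the right side of \eqref{eq:delay} is bounded in absolute
value by $(Q'(0)-m_0)\mu(s)+C\eta'$. Integrating over a further time
$\sqrt R$ gives
\[
 \mu(s+2\sqrt R)\le\Big(1-\frac{m_0}{Q'(0)}\Big)\mu(s)+C\eta'.
\]
Apply this $\lfloor\sqrt R/8\rfloor$ times, starting from
$\mu(3R/4)\le2\delta$.
\end{proof}

\section{Behavior of moments}\label{sec:mom}

The moments $M_j$, $0\le j\le n$, are continuous in time, and
$\dot M_n=nM_{n-1}(u-\bar u)$. In particular $u=\bar u$ when $\chi=0$.

\begin{lem}\label{lem:die}
For every solution, $N(t)\to0$. If the support of $f_0$ is unbounded,
then every characteristic dies and $M_n(t)\to\rho$.
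\end{lem}

\begin{proof}
If $N\not\to0$, there are two characteristics $x_1<x_2$ that never die
and have finite labels. They are bounded, because
$x_2^nF(t,x_2)\le\rho$. But
\[
 \frac d{dt}(x_2-x_1)\ge\nu x_2^{-1-\nu}(x_2-x_1),
\]
which is a contradiction.

Let the support be unbounded. Then $N\to0$ means that
$\psi_t(0)\to\infty$, so all characteristics die. It follows that
$\liminf u=0$, since otherwise large particles would grow forever. For
$\chi>0$, the energy $\mathcal H:=\frac\chi2u^2+\frac n{n-\nu}M_{n-\nu}$
satisfies
\[
 \dot{\mathcal H}=-n\int x^{n-1}(u-x^{-\nu})^2f\le0.
\]
Also $M_{n-\nu}\le\rho^{1-\nu/n}N^{\nu/n}\to0$. Hence $\mathcal H\to0$,
so $u\to0$ and $M_n\to\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:any}]
The function $\zeta:=\sum_{j\le k}\pi_j^{1/2}$ solves
$\zeta'=-\zeta^2/2-\EE_k$, and $W(1+\zeta)\le\zeta^2/2$. If
$\eps\le\EE_k$ for all large $\tau$, then $1+\zeta$ is a subsolution of
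\eqref{eq:r}. The characteristics above it never die, contrary to Lemma
\ref{lem:die}.
\end{proof}

From now on the datum is as in Theorem \ref{thm:main} or Theorem
\ref{thm:first}. Thus \eqref{eq:x0} holds, $B(t)\to\infty$ and
$M_n\to\rho$.

\begin{lem}\label{lem:mom}
For large $t$,
\[
 B(t)=\log t+O(1),\qquad
 L(t)\asymp x_S(t,B(t)+1)\asymp t^{1/(1+\nu)},
\]
and $u=\bar u\,(1+O(t^{-c}))$. Moreover, $B$ and $\log\bar u$ are
uniformly H\"older continuous in $\log t$ on intervals of length one.
\end{lem}

\begin{proof}
\textbf{Step 1: The length scale.}
For large integers $k$, choose $t_k$ with $B(t_k)=k$. Since
$NL^n\asymp1$, we have $L\asymp L_k:=e^{k/(1+\nu)}$ on $[t_k,t_{k+1}]$.
The position of the label $k+2$ is also comparable to $L_k$ there. Set
\[
 \Delta_k:=e^{-k}(t_{k+1}-t_k),\qquad q_k:=x_S(t_k,k+1)/L_k.
\]
By \eqref{eq:K2}, $q_k\le C$. By \eqref{eq:K},
$x_S(t_k,S)\asymp q_kL_k$ for $k+1\le S\le k+2$. Along a characteristic,
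$\log x_S$ grows at the rate $\nu x^{-1-\nu}$. Therefore
\begin{equation}\label{eq:q}
 q_{k+1}\ge cq_ke^{c\Delta_k}.
\end{equation}

The distance between the labels $k+1$ and $k+2$ is at most $Cq_kL_k$ at
time $t_k$. It reaches $x(t,k+2)/2$ before the label $k+1$ dies, and
until then its logarithm grows at a rate at most $Ce^{-k}$. Thus
$q_ke^{C\Delta_k}\ge c$. With \eqref{eq:q} this gives
$q_{k+1}\ge cq_k^{1-c'}$ for some $c'\in(0,1)$. Hence $\inf q_k>0$, and
then $\Delta_k\le C$ by \eqref{eq:q}.

Since $\frac d{dt}x^{1+\nu}\ge-(1+\nu)$, the label $k+1$ needs a time at
least $ce^k$ to die after $t_k$. So $\Delta_k\ge c$ and $t_k\asymp e^k$.
This proves the claims on $B$ and $L$. The claim on $x_S$ follows from
\eqref{eq:K2} and from the fact that $x_S$ increases in time at a fixed
label.

\textbf{Step 2: The supersaturation.}
We now know that $\bar u\asymp t^{-\nu/(1+\nu)}$ and
$M_{n-1}\asymp t^{-1/(1+\nu)}$. If $\chi>0$, then
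$\chi\dot u=-nM_{n-1}(u-\bar u)$. Fix $\vartheta\in(\frac1{1+\nu},1)$. Up
to an error smaller than any power of $1/t$, the value $u(t)$ is an
average of $\bar u$ over $[t-t^\vartheta,t]$. In all cases, then,
$u\le C\bar u$.

Let $0\le d\le1$. By \eqref{eq:K3}, between the times $t$ and $(1+d)t$
the quantity $x^{1+\nu}$ changes by at most $C(1+a)^C\,td$, and $B$
changes by at most $Cd^{1/(1+\nu)}$. So each $M_j$ changes by a factor
$1+O(d^c)$. This proves the H\"older bounds. The averaging property then
gives $u=\bar u(1+O(t^{-c}))$.
\end{proof}

\section{Asymptotics near the profile}\label{sec:local}

In this section we assume that, as $\tau\to\infty$,
\begin{equation}\label{eq:conv}
 \eps(\tau)\to0,\qquad
 a(\tau,T)\to T\quad\text{in }C^1_{\rm loc}(0,\infty).
\end{equation}
This is proved independently in Section \ref{sec:global}. Put
\[
 \delta(\tau):=\tau^{-2}+\sup_{s\ge\tau/2}|\eps(s)|,
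 \qquad p:=\log S_T .
\]
Given a large time $\tau_0$, we write $\delta:=\delta(\tau_0)$ and
$R:=\delta^{-1/5}\le\tau_0^{2/5}$. We call a characteristic
\emph{selected} if $T\in[R/4,3R]$ at time $\tau_0-R$. A selected
characteristic reaches $T=1$ at a time $\tau_0+O(R)$. By \eqref{eq:conv}
and Lemma \ref{lem:mom}, its label is
\begin{equation}\label{eq:label}
 S=\tau_0+O(R).
\end{equation}

\subsection{The nonlinear form of the gap estimate}

\begin{lem}\label{lem:closure}
Let $\tau\ge\tau_0/2$, and suppose that $|p(\tau,\cdot)|\le\bar p\le1/10$
on $[0,R]$. Then
\[
 \int_0^Rm(T)\big(p(\tau,T)+\eps(\tau)\omega(T)\big)\,dT
 =O(\bar p^2+\delta^2).
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:mom}, the mean over the living particles of
\[
 \frac n{\nu(1+\nu)}\,r^{n-1}(uX^\nu-r^{-\nu})
\]
is $O(e^{-c\tau})$. For $r<1$ this function equals
$bz-z'(1+\eps\omega)$, and the normalized distribution of the particles
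is $bS_Te^{-ba}\,dT$. By Lemma \ref{lem:dist}, the particles beyond $T=R$
contribute $O(e^{-cR})$. Integrating the term $bz$ by parts, we find
\[
 \int_0^Rz'e^{-ba}\big((1+\eps\omega)e^p-1\big)\,dT
 =O(e^{-c\tau}+e^{-cR})=O(\delta^2).
\]
Now expand $e^p$, and use $|e^{-ba}-e^{-bT}|\le C\bar p\,Te^{-bT/2}$.
\end{proof}

\begin{prp}\label{prp:local}
Fix $C_0>0$ and let $\tau_0$ be large. Suppose that at time $\tau_0-R$
all selected characteristics satisfy $|\{T,S\}-\lambda|\le\eta$, where
$|\lambda|+\eta\le C_0\delta$. Then
\[
 |\eps(\tau_0)-\lambda|\le C(\eta+\delta^{11/10}).
\]
Moreover, $|p|\le C\delta R^2$ along the selected characteristics, from
time $\tau_0-R$ until they die.
\end{prp}

\begin{proof}
We measure time from $\tau_0-R$, and write $\varphi(T):=p(0,T)$. By
\eqref{eq:T} and \eqref{eq:evol}, along a selected characteristic
\begin{equation}\label{eq:p}
 \dot T=-1+O(\delta R^2),\qquad \dot p=\eps\,\omega'(T).
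\end{equation}
Thus $p$ changes by $O(\delta R^2)$ before the characteristic dies.
Following it to $T=1$ and using \eqref{eq:conv}, we see that
$\bar\varphi:=\sup_{[R/4,3R]}|\varphi|$ tends to zero as
$\tau_0\to\infty$.

Below, $\tau\in[R/2,R]$ and $T\in[0,R]$. The characteristic through
$(\tau,T)$ is selected, and its position at time $s\le\tau$ is
\begin{equation}\label{eq:back}
 (T+\tau-s)\big(1+O(\delta R^2)\big).
\end{equation}

\textbf{Step 1: The size of $\varphi$.}
By \eqref{eq:schw}, $(e^{-\varphi/2})''=O(\delta)$ on $[R/4,3R]$. Hence
$\varphi=\ell+O(\delta R^2+\bar\varphi^2)$ there, for an affine function
$\ell$ of slope $O(1/R)$. It follows that
\[
 p(\tau,T)=\ell(T+\tau)+O(\delta R^2+\bar\varphi^2).
\]
Lemma \ref{lem:closure} gives
$\int_0^Rm(T)\ell(T+\tau)\,dT=O(\delta R^2+\bar\varphi^2)$. Using this at
$\tau=R/2$ and at $\tau=R$, we get the same bound for $\ell$ on
$[R/4,3R]$. So $\bar\varphi\le C(\delta R^2+\bar\varphi^2)$, and
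therefore $\bar\varphi\le C\delta R^2$. This proves the bound on $p$.

By interpolation, $|\varphi'|\le C\delta R$. Consequently
\begin{equation}\label{eq:phi2}
 \varphi''=\tfrac12\varphi'^2-e^{2\varphi}\{T,S\}
 =-\lambda+O(\eta+\delta^2R^2).
\end{equation}

\textbf{Step 2: The linearized equation.}
From \eqref{eq:p}, \eqref{eq:back}, the bound on $\varphi'$ and the
inequality $|\omega''|\le C\omega'/T$, we obtain
\[
 p(\tau,T)=\varphi(T+\tau)
 +\int_0^\tau\eps(s)\,\omega'(T+\tau-s)\,ds+O(\delta^2R^4).
\]
Insert this in Lemma \ref{lem:closure}. Since $\delta^2R^4=\delta^{6/5}$,
equation \eqref{eq:volt} holds on $[R/2,R]$ up to $O(\delta^{6/5})$, with
\[
 P(\tau):=-\int_0^Rm(T)\varphi(T+\tau)\,dT.
\]
By \eqref{eq:phi2}, $P''=m_0\lambda+O(\eta+\delta^{6/5})$. Proposition
\ref{prp:gap} now gives the result.
\end{proof}

\subsection{Transport of the Schwarzian derivative}

Write $h:=r_S$. We first follow a large particle from its initial
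position to the neighborhood of $r=1$.

Assume (H0), and let $\sigma(S)$ be the value of $T_+$ at $\tau=0$ for a
large label $S$. The flow from $t=0$ to $t=1$ has the form
$x\mapsto x+O(1)$, and the $j$-th derivative of the remainder is
$O(x^{-j-\nu})$ for $j=1,2,3$. Also $dT_+/d\log r=r/W=1+\nu+O(1/r)$, and
the derivatives of the remainder in $\log r$ are $O(1/r)$. Hence, with
$y:=\log S$,
\[
 \sigma=(1+\nu)\Phi(y)+\text{const}+O(S^{-c}),
\]
and this relation may be differentiated three times in $y$. In
particular,
\begin{equation}\label{eq:sigma}
 \sigma\asymp\log S,\qquad \sigma'\asymp\frac1S,\qquad
 S^2\{\sigma,S\}=\tfrac12+\{\Phi,y\}+O(S^{-c}).
\end{equation}

\begin{lem}\label{lem:entry}
Assume {\rm(H0)}, let $S$ be large, and put $\delta_1:=\delta(\sigma)$.
Let $1\le A\le\sigma/4$, with $\delta_1A^2$ small enough. Suppose that
$|\eps-\lambda_1|\le\eta_1$ on $[\sigma-2A,\sigma+2A]$. Then the label
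$S$ reaches $T_+=-A$ at a time $\tau_1\in[\sigma,\sigma+2A]$. At that
time $h\asymp(SA^2)^{-1}$, and
\[
 \{r,S\}=\{\sigma,S\}+\sigma'^2\lambda_1
 +S^{-2}\,O\big(\eta_1+\delta_1A^{-1}+\delta_1^2A^2+A^{-3}\big).
\]
\end{lem}

\begin{proof}
Until time $\sigma/2$, the function $\omega_+$ and its derivatives are
$O(e^{-c\sigma})$ along the characteristic. After that time,
$|\eps|\le\delta_1$. So by \eqref{eq:T} and \eqref{eq:evol}, as long as
$T_+\ge-A$,
\[
 \dot T_+=-1+O(\delta_1A^2),\qquad
 \tau=\sigma-T_+ +O(\delta_1A^3),
\]
and $\partial_ST_+=\sigma'\,(1+O(\delta_1A^2))$. This gives the claims on
$\tau_1$ and on $h=W\partial_ST_+$.

By \eqref{eq:evol}, at time $\tau_1$
\[
 \{T_+,S\}=\{\sigma,S\}
 -\sigma'^2\int_{-A}^\sigma\eps\,\omega_+'''\,dT_+
 +O(S^{-2}\delta_1^2A^2).
\]
The range $T_+>A$ contributes $O(\delta_1/A)$ to the integral. On the
remaining range, $\eps=\lambda_1+O(\eta_1)$. The function $\omega_+'''$
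is integrable on $\mathbb R$, and \eqref{eq:omega} gives
$\int_{-A}^A\omega_+'''=-1+O(1/A)$. Finally, by \eqref{eq:schw} and
\eqref{eq:omega}, passing from $\{T_+,S\}$ to $\{r,S\}$ costs
$O(S^{-2}A^{-3})$.
\end{proof}

Next we follow a selected characteristic backwards from time $\tau_0-R$,
up to the time $\tau_2$ at which $T=\kappa_0\delta^{-1/2}$. The constant
$\kappa_0$ is fixed so small that $|\eps\omega|\le1/2$ along the way and
$\tau_2\ge\tau_0/2$. By \eqref{eq:evol} and \eqref{eq:conv},
$T_S\asymp1$ on this stretch. Together with \eqref{eq:label} and
$B=\tau+O(1)$, this gives
\begin{equation}\label{eq:tau2}
 h(\tau_2)\asymp\delta,\qquad a(\tau_2)\asymp\delta^{-1/2}.
\end{equation}
On the same stretch, $\{T,S\}$ changes by at most
$C\delta\int_{R/4}^\infty|\omega'''|\le C\delta^{6/5}$. At time $\tau_2$
it differs from $\{r,S\}$ by $O(\delta^{3/2})$.

By \eqref{eq:conv}, particles of large height at large times satisfy
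$r\ge1-o(1)$, so $W'''$ is bounded at their positions. Applying
\eqref{eq:evol} to \eqref{eq:r}, we conclude that for any large
$\tau_1\le\tau_2$,
\begin{equation}\label{eq:link}
 \{T,S\}\big|_{\tau_0-R}=\{r,S\}\big|_{\tau_1}+O(J+\delta^{6/5}),
 \qquad J:=\int_{\tau_1}^{\tau_2}h^2\,d\tau .
\end{equation}

\subsection{The first correction}

\begin{proof}[Proof of Theorem \ref{thm:first}, assuming \eqref{eq:conv}]
\textbf{Step 1: Unbounded support.}
Fix $A$ and let $\tau_0\to\infty$. For a selected characteristic, apply
Lemma \ref{lem:entry} with $\lambda_1=0$ and $\eta_1=\delta_1\to0$. By
\eqref{eq:label} and \eqref{eq:sigma},
\begin{equation}\label{eq:lam}
 \{r,S\}\big|_{\tau_1}=\lambda+\big(O(1/A)+o(1)\big)\tau_0^{-2},
 \qquad
 \lambda:=\frac{\frac12+\{\Phi,y\}|_{y=\log\tau_0}}{\tau_0^2}.
\end{equation}

We now bound $J$. Since $\eps\to0$, the characteristic stays below
$r(\tau_1)\le1+C/A$ after time $\tau_1$. On $[\tau_1,\tau_2]$ its height
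$a$ is at least $c\delta^{-1/2}$. So by \eqref{eq:conv}, the label
$S-a/2$ lies above $1-1/A$ when $\tau_0$ is large. Then \eqref{eq:K2}
gives
\[
 h\le\frac C{Aa}\qquad\text{on }[\tau_1,\tau_2].
\]
On the other hand, $\frac d{d\tau}\partial_S\log h=-W''h$ and
$W''\asymp1$. Hence \eqref{eq:K} gives
\[
 \int_{\tau_1}^\tau h\le\frac C{a(\tau)} .
\]
Split $[\tau_1,\tau_2]$ according to the dyadic size of $a$. The last two
bounds and \eqref{eq:tau2} yield $J\le C\delta/A$, with $C$ independent
of $A$.

Since $A$ is arbitrary, \eqref{eq:link} shows that
\begin{equation}\label{eq:sel}
 \{T,S\}\big|_{\tau_0-R}=\lambda+o(\delta),
\end{equation}
uniformly over the selected characteristics. By Proposition
\ref{prp:local},
\[
 \eps(\tau_0)=\lambda+o(\delta(\tau_0)).
\]
As $\delta(\cdot)$ is nonincreasing, this implies
$\delta(2\tau)\le C\tau^{-2}+\frac18\delta(\tau)$ for large $\tau$.
Therefore $\delta(\tau)=O(\tau^{-2})$, and
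$\eps(\tau_0)=\lambda+o(\tau_0^{-2})$.

\textbf{Step 2: Compact support.}
The characteristic starting from $x_*$ never dies, because $M_n=\rho$.
Given $A$, we choose a large time $\tau_1$, independent of $S$, with two
properties. After $\tau_1$ this characteristic stays below $r=1+1/A$,
which is possible because $\eps\to0$. After $\tau_1$ the height at
$r=1-1/A$ is bounded, which is possible by \eqref{eq:conv}.

The flow up to time $\tau_1$ is smooth near $x_*$, and
$x_0(S)=x_*-cS^{-1/\alpha}$. So, as $S\to\infty$,
\[
 \{r,S\}\big|_{\tau_1}=\{x_0,S\}+O(x_0'^2)
 =\frac{1-\alpha^{-2}+o(1)}{2S^2}.
\]
This replaces \eqref{eq:lam}, and the rest of Step 1 applies unchanged.
\end{proof}

\subsection{The full expansion}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming \eqref{eq:conv}]
Under (H1), $\{\Phi,y\}=O(y^{-2-\theta})$. Theorem \ref{thm:first} gives
$\eps\sim1/(2\tau^2)$, which is \eqref{eq:main} for $k=0$. In particular
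$\delta(\tau)\asymp\tau^{-2}$. We now use Lemma \ref{lem:entry} with
$A:=\sigma^{9/10}$.

\textbf{Step 1: A better bound on $J$.}
On $[\tau_1,\tau_2]$ we have $\eps>0$, so $r$ decreases, and it is
uniformly close to $1$. The function $\zeta:=\tau(r-1)$ satisfies
\[
 \tau\dot\zeta=\zeta-\tau^2W(r)-\tau^2\eps\le\zeta-0.49\,\zeta^2-0.49 .
\]
For $\zeta\le0.6$ the right side is at most $-c(1+\zeta^2)$. Since
$\zeta$ remains finite until time $\tau_2$, it follows that $\zeta>0.6$
on $[\tau_1,\tau_2/C_1]$, for some constant $C_1$.

We have $\dot h=-W'(r)h$. Therefore
\[
 h(\tau)\le h(\tau_1)(\tau_1/\tau)^{0.55}
 \qquad\text{on }[\tau_1,\tau_2/C_1].
\]
The function $h$ decreases while $r>1$ and increases afterwards. So on
$[\tau_2/C_1,\tau_2]$ it is bounded by its values at the endpoints. Thus
\begin{equation}\label{eq:J}
 J\le C\tau_1h(\tau_1)^2+C\tau_2h(\tau_2)^2
 \le CS^{-2}\sigma^{-13/5}+CS^{-3}.
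\end{equation}

\textbf{Step 2: Induction on $k$.}
Suppose that \eqref{eq:main} holds for $k$. On $[\sigma-2A,\sigma+2A]$
the function $\EE_k$ varies by $O(\sigma^{-21/10})$. We may therefore
take $\lambda_1=\EE_k(\sigma)$ and $\eta_1=o(\pi_k(\sigma))$ in Lemma
\ref{lem:entry}. The other errors in that lemma are
$O(S^{-2}\sigma^{-11/5})$. By \eqref{eq:sigma}, \eqref{eq:link} and
\eqref{eq:J}, the selected characteristics satisfy
\[
 S^2\{T,S\}\big|_{\tau_0-R}
 =\tfrac12+(S\sigma')^2\EE_k(\sigma)+o(\pi_k(y)),\qquad y=\log S.
\]

Put $\beta:=(1+\nu)\Phi'(\infty)$. By (H1), both $S\sigma'$ and
$\sigma/y$ equal $\beta+O(y^{-\theta})$. Furthermore,
\[
 \beta^2\EE_k(\beta y)=\EE_k(y)+O\big(y^{-2}(\log y)^{-3}\big)
 =\EE_k(y)+o(\pi_k(y)).
\]
By definition, $\EE_{k+1}(S)=S^{-2}(\frac12+\EE_k(\log S))$ and
$\pi_{k+1}(S)=S^{-2}\pi_k(\log S)$. Using \eqref{eq:label}, we arrive at
\[
 \{T,S\}\big|_{\tau_0-R}=\EE_{k+1}(\tau_0)+o(\pi_{k+1}(\tau_0)).
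\]
Proposition \ref{prp:local} now gives \eqref{eq:main} for $k+1$.

\textbf{Step 3: The distance to the profile.}
By \eqref{eq:sel}, \eqref{eq:evol} and \eqref{eq:omega}, we have
$\{T,S\}=O(\delta)$ at time $\tau_0-1$ for $1/2\le T\le R+3$. Proposition
\ref{prp:local} gives $|p|\le C\delta R^2$ along these characteristics,
so $p^2=O(\delta)$. Hence, by \eqref{eq:schw},
\[
 p(\tau_0-1,T)=\ell(T)+O(\delta T^2)
\]
on this range, for an affine function $\ell$ with bounded coefficients.
Following the characteristics for a time $s=1$ or $s=2$, we get
\[
 p(\tau_0-1+s,T)=\ell(T+s)+O(\delta(1+T)^2)\qquad(0\le T\le R).
\]
Lemma \ref{lem:closure}, used at these two times, shows that both
coefficients of $\ell$ are $O(\delta)$. So at time $\tau_0$,
\[
 |S_Te^{-ba}-e^{-bT}|\le C\delta(1+T)^3e^{-bT}\qquad(0\le T\le R).
\]
The particles beyond $T=R$ contribute $O(e^{-cR})$ to all normalized
moments of order at most $n$. The normalization of $g$ is fixed by
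$\int r^ng=\rho+O(e^{-c\tau_0})$. This proves the upper bound in
\eqref{eq:rate}.

Finally, $\bar uX^\nu$ is the ratio of two moments of $g$, and for
$g_\rho$ this ratio equals $1+\nu$. By Lemma \ref{lem:mom},
\[
 |\eps(\tau)|\le C\int(1+r^n)|g-g_\rho|\,dr+Ce^{-c\tau}.
\]
Since $\eps\sim1/(2\tau^2)$, the lower bound follows.
\end{proof}

\section{Global convergence}\label{sec:global}

The next lemma completes the proofs of Theorems \ref{thm:intro},
\ref{thm:main} and \ref{thm:first}. It uses only Sections \ref{sec:dist}
and \ref{sec:mom}.

\begin{lem}
For the data of Theorems \ref{thm:main} and \ref{thm:first}, the
convergence \eqref{eq:conv} holds.
\end{lem}

\begin{proof}
\textbf{Step 1: Limit solutions.}
Let $t_j\to\infty$. Measure time in units of $t_j$, size in units of
$t_j^{1/(1+\nu)}$ and $u$ in units of $t_j^{-\nu/(1+\nu)}$, and subtract
$\log t_j$ from the labels. This leaves the equation of the
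characteristics unchanged. By Lemmas \ref{lem:dist} and \ref{lem:mom},
along a subsequence the functions $u$, $B$, $x$ and $x_S$ converge locally
uniformly on $\{t>0,\ S>B(t)\}$. It suffices to show that every such
limit is the self-similar solution. We keep the same letters for the
limit.

The limit satisfies $u=\bar u\asymp t^{-\nu/(1+\nu)}$, and the bounds of
Lemma \ref{lem:mom} hold for all $t>0$. By \eqref{eq:K},
\begin{equation}\label{eq:Klim}
 -C/a\le\partial_S\log x_S\le0 .
\end{equation}
Also $x(t,S)\to0$ as $S\downarrow B(t)$. Otherwise, by continuous
dependence on the position at an earlier time, labels slightly below
$B(t)$ would still be alive at time $t$.

For $s<t$ we have $x(t,S)\le x(s,S)+Ct^{1/(1+\nu)}$, and $x(s,S)\to0$ as
$s\to0$ by \eqref{eq:K3}. Hence
\[
 \xi(t):=\lim_{S\to\infty}x(t,S)\asymp t^{1/(1+\nu)},
\]
and $\xi$ is a characteristic.

Before the limit, $S_x=\psi_t'/x_0'(S)$. By \eqref{eq:x0}, the ratio of
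any two values of $x_0'$ on a bounded interval of shifted labels tends
to $1$. So by Lemma \ref{lem:flow}, in the limit $S_x^{-1/2}$ is convex
and nonincreasing on $(0,\xi)$. It vanishes at $\xi$, because
$S\to\infty$ there. It follows that $S_x(\xi-x)^2$ is nondecreasing in
$x$.

In the rest of the proof, $r:=x/\xi$ and $Y:=1/(1-r)$. Then
$S_Y=S_x(\xi-x)^2/\xi$. With \eqref{eq:Klim}, we obtain for heights
$a\le a'$ that
\begin{equation}\label{eq:slow}
 1\le\frac{S_Y(a')}{S_Y(a)}\le\Big(\frac{a'}a\Big)^C .
\end{equation}
At height one, $S_Y\asymp1$ and $Y\ge Y_0$ for a constant $Y_0>1$.

\textbf{Step 2: Change of variables.}
Introduce the time $s\in\mathbb R$ by $ds=\xi^{-1-\nu}dt$, so that
$ds\asymp d\log t$. Put $\kappa:=u\xi^\nu$. The characteristics satisfy
\[
 \frac{dY}{ds}=(\kappa-1-\nu)Y-\Gamma(Y),\qquad
 \Gamma(Y):=\nu(1+\nu)Y^2W(r)=\sum_{j\ge0}\gamma_jY^{-j},
\]
where all $\gamma_j>0$ and $\gamma_0=\nu(1+\nu)/2$. The function
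$E:=-Y\Gamma'/\Gamma$ is the mean of $j$ for the weights
$\gamma_jY^{-j}$. So $E$ is positive and decreasing on $(1,\infty)$, and
$E\le C/Y$ for $Y\ge Y_0$.

Let $I>0$ solve $dI/ds=(1+\nu-\kappa)I$, and set $w:=IY$. Then
$dw/ds=-I\,\Gamma(w/I)$. Write $\Theta(s,S):=S_w=S_Y/I$. Along a
characteristic, $\frac d{ds}\log\Theta=\Gamma'(Y)$. Thus, for $s'<s$,
\begin{equation}\label{eq:Theta}
 \log\frac{\Theta(s',S)}{\Theta(s,S)}
 =\int_{s'}^s|\Gamma'(Y)|
 =\int_{w(s)}^{w(s')}E\Big(\frac wI\Big)\frac{dw}w .
\end{equation}
In the last integral, $I$ is evaluated at the time when the
characteristic is at $w$.

\textbf{Step 3: Bounds on $I$.}
For large $A$, let
\[
 Z_A(s):=I(s)\,\Theta(s-A,B(s)+1).
\]
By \eqref{eq:Theta}, $c\le Z_A\le Ce^{CA}$. Choose $s$ with
$Z_A(s)\ge\frac12\sup Z_A$, and let $s'\in[s-A,s]$. At time $s'-A$, the
labels $B(s')+1$ and $B(s)+1$ both have height comparable to $A$. By
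\eqref{eq:slow} and \eqref{eq:Theta},
\[
 \Theta(s'-A,B(s')+1)\ge c\,\Theta(s'-A,B(s)+1)
 \ge c\,\Theta(s-A,B(s)+1).
\]
Since $Z_A(s')\le2Z_A(s)$, this gives $I(s')\le CI(s)$. Using
\eqref{eq:Theta} once more,
\[
 \log Z_A(s)\le C+CI(s)\int_{w(s)}^\infty\frac{dw}{w^2}\le C,
\]
with $C$ independent of $A$.

Therefore $\Theta(-\infty,S)$ is finite and positive for every label. By
\eqref{eq:slow} it does not depend on $S$, because the ratio of the
heights of two labels tends to $1$ as $s\to-\infty$. Multiplying $I$ by a
constant, we may assume that $\Theta(-\infty,S)=1$. Then
$I=\lim_{A\to\infty}Z_A$, so $c\le I\le C$. In particular $w\to\infty$
along each characteristic as $s\to-\infty$, and
\begin{equation}\label{eq:SY}
 S_Y(s,Y)=I(s)\exp\left(-\int_{I(s)Y}^\infty
 E\Big(\frac wI\Big)\frac{dw}w\right).
\end{equation}

\textbf{Step 4: $I$ is constant.}
Given a height function $a$ on $[0,1)$, let $\mathcal R[a]$ be the ratio
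of the moments of orders $n-1-\nu$ and $n-1$ of the distribution with tail
$e^{-ba(r)}$. The relation $u=\bar u$ says that
$\kappa(s)=\mathcal R[a(s,\cdot)]$.

If $a_1-a_2$ is nondecreasing, then
$\mathcal R[a_1]\ge\mathcal R[a_2]$. The inequality is strict if
$a_1-a_2$ is strictly increasing. This is immediate when $n=1+\nu$. When
$n>1+\nu$, the number $1/\mathcal R[a]$ is a fixed multiple of the mean
of $r^\nu$ for the weight $r^{n-2-\nu}e^{-ba}dr$, and the claim is
Chebyshev's integral inequality.

Let $\bar I:=\sup I$ and $\underline I:=\inf I$. Since $E$ decreases,
\eqref{eq:SY} gives
\[
 \frac{\gamma_0I}{\Gamma(IY/\bar I)}\le S_Y
 \le\frac{\gamma_0I}{\Gamma(IY/\underline I)},
\]
where the lower bound holds for $IY>\bar I$. Note also that
$\gamma_0\,dY/\Gamma(Y)=dT(r)/2$.

The function $I$ is bounded and $C^1$ on $\mathbb R$. So there are times
$s_j$ with $I(s_j)\to\bar I$ and $I'(s_j)\to0$, and then
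$\kappa(s_j)\to1+\nu$. As $S_Y\le\bar I$, a subsequence of
$a(s_j,\cdot)$ converges locally uniformly to some $a_\infty$. By the
lower bound on $S_Y$, the function $a_\infty-\bar IT/2$ is nondecreasing.
Hence
\[
 1+\nu=\mathcal R[a_\infty]\ge\mathcal R[\bar IT/2].
\]
The same argument at the infimum gives
$1+\nu\le\mathcal R[\underline IT/2]$. By strict monotonicity,
$\bar I=\underline I$.

\textbf{Step 5: Conclusion.}
We have shown that $\kappa\equiv1+\nu$ and $a=IT(r)/2$, with $I$
constant. Thus $\dot\xi=\nu\xi^{-\nu}$, so $\xi=X(t)$ and $\eps\equiv0$.
Labels are conserved and $dT/d\log t=-1$, so
$B=\frac I2\log t+\text{const}$. Since $B=\log t+O(1)$, we find $I=2$ and
$a=T$. Every limit is therefore the self-similar solution, which proves
\eqref{eq:conv}.
\end{proof}

\end{document}
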